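\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The regulator of a typical real quadratic field]{Periodic points of the Farey map and the regulator of a typical real quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for almost all $D$, the regulator of $\Q(\sqrt D)$ is at least $(\log D)^{1+\log2-\epsilon}$. The same bound then holds for the length and the period of every periodic point of the Farey map of discriminant $D$. Here $1+\log2=1.693\ldots$, and the best previous exponent was $3/2$. The proof shows that the units of $2^k$ suitably matched fields have a product which is a $2^{k-1}$th power in their compositum, and then bounds the height of the root from below. The method also shows that on almost all quadratic twists $E_n$ of any elliptic curve over $\Q$, every rational point of infinite order has canonical height at least $(\log n)^{1+\log2-\epsilon}$. The earlier bounds for this problem were of order $\log n$.
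\end{abstract}

\maketitle

\section{Introduction}

The coding of geodesics by continued fractions \cite{Se} attaches a closed geodesic in the modular surface to each periodic point of the Gauss map. Pollicott \cite{P} proved that these points equidistribute when they are listed by the length of the geodesic, and Heersink \cite{He} did the same for the Farey map. A periodic point is also a quadratic irrational, and so has a discriminant $D$. Its length is at least twice the regulator $R(D)$ of $\Q(\sqrt D)$. Listing by length gives precise asymptotics, as Sarnak \cite{Sa} showed for class numbers. Listing by discriminant, as Gauss did, is much harder, because very little is known about how the length depends on $D$.

The trivial bound is $R(D)\gg\log D$ for squarefree $D$, while Hooley's heuristics \cite{Ho} suggest that $R(D)=D^{1/2-o(1)}$ for almost all $D$. Fouvry and Jouve obtained $R(D)>(7/4-\epsilon)\log D$ for almost all $D$ \cite{FJ1}, and $R(D)>(3-\epsilon)\log D$ for a positive proportion \cite{FJ2}. Reuss \cite{R} extended the latter bound to almost all $D$. (These three results are stated in terms of Pell's equation or of the fundamental unit.) Recently Diao \cite{D}, using the approximate determinant method, showed that the constant $3$ can be replaced by any number, and that the class numbers of indefinite binary quadratic forms satisfy
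\begin{equation}\label{diao}
\sum_{D\le x}h(D)\ll\frac{x^{3/2}(\log\log x)^{1/2}}{(\log x)^{3/2}}.
\end{equation}
Through the class number formula, this gives $R(D)>(\log D)^{3/2-\epsilon}$ for almost all $D$.

Our goal is to prove that
\[R(D)>(\log D)^{1+\log2-\epsilon}\]
for almost all $D$. We do not count solutions of Pell's equation. The trivial bound comes from the fact that a unit is congruent to its conjugate modulo the ramified primes, and we apply this fact to a much smaller unit in a larger field. Fix $d$ and $k$ pairs of primes, and form the $2^k$ products of $d$ with one prime from each pair. If the corresponding units agree in a short list of invariants, then their product has a root in the compositum whose height is about $2^{-k}$ times their common regulator. This root still satisfies the congruence modulo $d$, which forces the regulator to be $\gg2^k\log d$. A combinatorial argument finds such a configuration in any large set of integers, with $k$ nearly $\log\log x$.

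Several ingredients are borrowed. Summing cocycles over cubes of quadratic twists, and finding good cubes by Ramsey theory, are ideas of Smith \cite{Sm}, who used them to study $2^\infty$-class groups and Selmer groups. Koymans and Pagano \cite{KP} developed them for the negative Pell equation. Bounding a height by means of a congruence at a ramified prime goes back at least to Amoroso and Dvornicich \cite{AD}, and our combinatorial lemma is a weighted form of a theorem of Erd\H{o}s \cite{E}. What we add is the use of a relation on a cube to bound heights, together with a short way of forcing such a relation.

The argument needs only Kummer theory and a height function, so it is not tied to Pell's equation. For the quadratic twists $E_n$ of an elliptic curve, Le Boudec \cite{LB} conjectured that the smallest rational point of infinite order almost always has height at least $n^{1/2-\epsilon}$, and proved a lower bound of order $\log n$. We obtain $(\log n)^{1+\log2-\epsilon}$. As far as we know, this is the first bound there that grows faster than $\log n$.

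In Section \ref{Sec2}, we relate periodic points to regulators and formulate the main theorem. In Section \ref{Sec3}, we construct the small unit and bound its height. In Section \ref{Sec4}, we carry out the counting and finish the proof. The appendix treats elliptic curves, as well as the exponents of imaginary quadratic class groups.

\section{Periodic points and regulators}\label{Sec2}

\subsection{Lengths and periods}
The Gauss and Farey maps of $[0,1]$ are given by
\[G(t)=\{t^{-1}\}\quad(t\ne0),\qquad F(t)=\min\left\{\frac{t}{1-t},\frac{1-t}{t}\right\}.\]
The nonzero periodic points of $F$ form the set $Q_F$ of iterates $F^j(\omega)$ of the purely periodic continued fractions $\omega=[\overline{a_1,\ldots,a_m}]$; see \cite[Proposition 2.1]{He}. Take $m$ minimal. Then the orbit of $\omega$ under $F$ has period $\per(\omega)=a_1+\cdots+a_m$. Its length is
\[\ell(\omega)=-2\sum_{j=1}^{m'}\log G^j(\omega),\]
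where $m'$ is the least even multiple of $m$. We regard $\per$ and $\ell$ as constant along the orbit. Since $m'\le2m$ and $G^{j-1}(\omega)^{-1}<a_j+1\le2^{a_j}$, we have
\begin{equation}\label{period}
\ell(\omega)\le3\per(\omega).\qquad(\omega\in Q_F)
\end{equation}

\subsection{Discriminants}
By a discriminant we mean a positive nonsquare integer $D\equiv0,1\pmod4$. The discriminant of $\omega\in Q_F$ is that of its primitive minimal polynomial over $\Z$, and it too is constant along the orbit. If it equals $D$, then it is classical that $e^{\ell(\omega)/2}$ is the least unit of norm $1$ exceeding $1$ in the order of discriminant $D$. We may therefore write $\ell(D)$ for $\ell(\omega)$.

For any positive nonsquare integer $D$, let $\varepsilon_D>1$ be the fundamental unit of the field $\Q(\sqrt D)$, and put $R(D)=\log\varepsilon_D$. For a discriminant $D$ we then have
\begin{equation}\label{length}
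\ell(D)\ge2R(D).
\end{equation}
Let $h(D)$ be the number of proper equivalence classes of primitive binary quadratic forms of discriminant $D$. This is also the number of oriented primitive closed geodesics of discriminant $D$. A theorem of Siegel \cite{Si} gives
\begin{equation}\label{siegel}
\sum_{D\le x}h(D)\ell(D)\ll x^{3/2}.
\end{equation}

\subsection{The main theorem}
We say that almost all integers have a property if the number of exceptions up to $x$ is $o(x)$. For $0<\alpha<1$, put
\[I(\alpha)=\alpha\log\alpha-\alpha+1,\]
so that $0<I(\alpha)<1$.

\begin{theorem}\label{T1}
Let $0<\alpha<1$. As $x\to\infty$, the number of positive nonsquare integers $D\le x$ such that $R(D)\le(\log x)^{1+\alpha\log2}$ is
\[\ll_\alpha\frac{x(\log\log x)^7}{(\log x)^{I(\alpha)}}.\]
In particular, for every $\epsilon>0$, almost all $D$ satisfy $R(D)>(\log D)^{1+\log2-\epsilon}$.
\end{theorem}

Thus for almost all $D$, every solution of $t^2-Du^2=1$ in positive integers has more than $(\log D)^{1.69}$ digits. For periodic points and class numbers, we obtain the following.

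\begin{corollary}\label{C1}
Let $\epsilon>0$. For almost all discriminants $D$:
\begin{itemize}
\item[(i)] every $\omega\in Q_F$ of discriminant $D$ has $\ell(\omega)$ and $\per(\omega)$ greater than $(\log D)^{1+\log2-\epsilon}$;
\item[(ii)] $h(D)<\sqrt D\,(\log D)^{-1-\log2+\epsilon}$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{period}, \eqref{length} and Theorem \ref{T1} with $\epsilon/2$ in place of $\epsilon$. By \eqref{siegel}, all but $O(x/\log\log x)$ of the discriminants $D\le x$ satisfy both $h(D)\ell(D)\le\sqrt x\log\log x$ and $D\ge x/\log\log x$. Now (ii) follows from (i), again with $\epsilon/2$.
\end{proof}

\begin{remark}
Theorem \ref{T1} is still far from Hooley's prediction, and it is weaker than what is known for special sparse families, where Yamamoto \cite{Y} obtained $R(D)\gg(\log D)^3$. Our gain over the trivial bound is a factor of $2$ for each usable prime factor of $D$, which explains the exponent $\log2$. We gain nothing when $D$ has few prime factors, and for this reason we do not improve \eqref{diao}.
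\end{remark}

\section{Units on a cube of quadratic fields}\label{Sec3}

Fix $\Qbar\subset\C$, let $G_\Q=\Gal(\Qbar/\Q)$, and let $\Av_\sigma$ denote the average over $G_\Q$ with respect to Haar measure. For a nonzero integer $n$, put $\chi_n(\sigma)=\sigma(\sqrt n)/\sqrt n$. Throughout this section, $k\ge2$ is fixed and
\[M=2^{k-1}.\]

\subsection{Cubes}
A \emph{$k$-factorization} is a tuple $(d;p_1,\ldots,p_k)$, where $d$ is a positive integer, the $p_i$ are odd primes, and $n=dp_1\cdots p_k$ is squarefree. A \emph{cube} is a set of $2^k$ distinct $k$-factorizations, called its vertices, of the form
\[(d;p_{1,v_1},\ldots,p_{k,v_k}).\qquad(v\in\{0,1\}^k)\]
The $2k$ primes $p_{i,j}$ are then distinct and do not divide $d$. For a given cube we write
\[n_v=d\prod_{i=1}^kp_{i,v_i},\qquad\chi_v=\chi_{n_v},\qquad K=\Q\left(\sqrt{p_{1,0}p_{1,1}},\ldots,\sqrt{p_{k,0}p_{k,1}}\right),\]
and we let $n_0$ and $\chi_0$ correspond to $v=(0,\ldots,0)$. The field $K$ has degree $2^k$ and is unramified at the odd primes dividing $d$. If $\sigma$ fixes $K$, then $\chi_v(\sigma)=\chi_0(\sigma)$ for all $v$.

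\begin{lemma}\label{Lchar}
Every cube has the following properties.
\begin{itemize}
\item[(i)] Let $A$ be an abelian group killed by $M$, and let $\phi:\{0,1\}^k\to A$ depend on at most one coordinate. Then $\sum_v\chi_v(\sigma)\phi(v)=0$ for all $\sigma\in G_\Q$.
\item[(ii)] $\Av_\sigma\left|\sum_v\chi_v(\sigma)\right|=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s_i=\chi_{p_{i,0}}(\sigma)+\chi_{p_{i,1}}(\sigma)\in\{0,\pm2\}$. If $\phi(v)=\phi_{v_j}$, then the sum in (i) equals
\[\chi_d(\sigma)\Big(\prod_{i\ne j}s_i\Big)\big(\chi_{p_{j,0}}(\sigma)\phi_0+\chi_{p_{j,1}}(\sigma)\phi_1\big),\]
and the product over $i\neq j$ is divisible by $M$. Also, $|\sum_v\chi_v(\sigma)|=\prod_i|s_i|$ is $2^k$ if $\sigma$ fixes $K$ and is $0$ otherwise. This gives (ii).
\end{proof}

\subsection{Generators for $2$-extensions}
We make the following choices once and for all. Let $c\in G_\Q$ be complex conjugation. For each odd prime $p$, choose $g_p$ in an inertia subgroup of $G_\Q$ above $p$ with $g_p(\sqrt p)=-\sqrt p$. This element acts trivially on every Galois extension of $\Q$ that is unramified at $p$. Finally, choose $g_2\in G_\Q$ which negates $\sqrt2$ and fixes $\sqrt p$ for every odd prime $p$.

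\begin{lemma}\label{Lgen}
Let $S$ be a finite set of primes containing $2$, and let $N/\Q$ be a Galois extension of $2$-power degree which is unramified at all primes outside $S$. Then $\Gal(N/\Q)$ is generated by the images of $c$ and of the $g_p$ with $p\in S$.
\end{lemma}

\begin{proof}
A proper subgroup of a finite $2$-group lies in a subgroup of index $2$. So if the claim failed, all these elements would fix a quadratic subfield $\Q(\sqrt m)$ of $N$, with $m\neq1$ squarefree. If $m<0$, then $c$ negates $\sqrt m$. If $m>1$, then $m$ has a prime factor $p$, which lies in $S$, and $g_p$ negates $\sqrt m$.
\end{proof}

\subsection{Kummer cocycles and colors}\label{ssec:color}
Let $\zeta=e^{2\pi i/M}$, and define $\kappa:G_\Q\to(\Z/M\Z)^\times$ by $\sigma(\zeta)=\zeta^{\kappa(\sigma)}$. For squarefree $n>1$, let $\theta_n>1$ be the positive real $M$th root of $\varepsilon_n^2$. The unit $\varepsilon_n^2$ has norm $1$, so $\sigma(\varepsilon_n^2)=\varepsilon_n^{2\chi_n(\sigma)}$. Hence there is a function $\psi_n:G_\Q\to\Z/M\Z$ such that
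\begin{equation}\label{psidef}
\sigma(\theta_n)=\zeta^{\psi_n(\sigma)}\theta_n^{\chi_n(\sigma)}.
\end{equation}
Applying this twice gives $\psi_n(\sigma\tau)=\psi_n(\sigma)\chi_n(\tau)+\kappa(\sigma)\psi_n(\tau)$. By induction,
\begin{equation}\label{word}
\psi_n(\sigma_1\cdots\sigma_m)=\sum_{j=1}^m\kappa(\sigma_1\cdots\sigma_{j-1})\,\psi_n(\sigma_j)\,\chi_n(\sigma_{j+1}\cdots\sigma_m).
\end{equation}

The field $N_n=\Q(\sqrt n,\zeta,\theta_n)$ is Galois over $\Q$ by \eqref{psidef}. It is obtained from $\Q(\sqrt n,\zeta)$ by adjoining an $M$th root of a unit. Its degree is therefore a power of $2$, and it is unramified at all primes not dividing $2n$. Since $\theta_n$ is also real, we have
\begin{equation}\label{unram}
\psi_n(c)=0,\qquad\psi_n(g_p)=0\quad\text{if }p\nmid2n.
\end{equation}

Define the \emph{color} of a $k$-factorization $(d;p_1,\ldots,p_k)$ of $n$ to be the list
\begin{equation}\label{color}
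\Big(\lfloor R(n)\rfloor;\ \big(\psi_n(g_q)\big)_{q\mid2d};\ \psi_n(g_{p_1}),\ldots,\psi_n(g_{p_k})\Big),
\end{equation}
where $q$ runs over primes. The last $k$ entries record only residues modulo $M$, and not the primes $p_i$ themselves. We call a cube \emph{monochromatic} if all of its vertices have the same color. For a cube, we abbreviate $\psi_{n_v}$ and $\theta_{n_v}$ to $\psi_v$ and $\theta_v$.

\begin{proposition}\label{Prel}
On a monochromatic cube, $\sum_v\psi_v(\sigma)=0$ for every $\sigma\in G_\Q$.
\end{proposition}

\begin{proof}
Let $N$ be the compositum of the fields $N_{n_v}$. All the functions $\psi_v$ factor through the finite $2$-group $\Gal(N/\Q)$. By Lemma \ref{Lgen}, we may therefore assume that $\sigma=\sigma_1\cdots\sigma_m$, where each $\sigma_j$ is $c$, or $g_q$ with $q\mid2d$, or one of the $g_{p_{i,a}}$.

For each such generator $g$, the function $v\mapsto\psi_v(g)$ depends on at most one coordinate. Indeed, it is zero for $g=c$, and it is constant for $g=g_q$ because the colors agree. For $g=g_{p_{i,a}}$, it equals the $i$th of the last $k$ entries of the common color when $v_i=a$, and it vanishes by \eqref{unram} when $v_i\ne a$. Summing \eqref{word} over the cube gives
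\[\sum_v\psi_v(\sigma)=\sum_{j=1}^m\kappa(\sigma_1\cdots\sigma_{j-1})\sum_v\chi_v(\sigma_{j+1}\cdots\sigma_m)\,\psi_v(\sigma_j),\]
and every inner sum vanishes by Lemma \ref{Lchar}(i).
\end{proof}

\subsection{The height of the root}
We can now prove the main result of this section.

\begin{theorem}\label{T2}
Every vertex of a monochromatic cube satisfies
\[R(n_v)\ge2^{k-3}(\log d-9).\]
\end{theorem}

\begin{proof}
Let $\eta=\prod_v\theta_v$. This is an algebraic unit greater than $1$. By \eqref{psidef} and Proposition \ref{Prel}, no root of unity appears in its conjugates:
\begin{equation}\label{conj}
\sigma(\eta)=\prod_v\theta_v^{\chi_v(\sigma)}.\qquad(\sigma\in G_\Q)
\end{equation}
In particular, every conjugate of $\eta$ is a positive real number.

We first show that these conjugates are small on average. Let $\rho$ be the common value of $\lfloor R(n_v)\rfloor$. Since $\log\theta_v=2R(n_v)/M$ and $0\le R(n_v)-\rho<1$, we get from \eqref{conj} that
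\[|\log\sigma(\eta)|=\frac2M\Big|\sum_v\chi_v(\sigma)R(n_v)\Big|\le\frac{2\rho}M\Big|\sum_v\chi_v(\sigma)\Big|+4.\]
Lemma \ref{Lchar}(ii) then yields
\begin{equation}\label{upper}
\Av_\sigma|\log\sigma(\eta)|\le\frac{2\rho}M+4.
\end{equation}

For the lower bound, consider the nonzero algebraic integer $\xi=(\eta-\eta^{-1})^2$. If $\sigma$ fixes $K$, then \eqref{conj} reads $\sigma(\eta)=\eta^{\chi_0(\sigma)}$. So $\beta=(\eta-\eta^{-1})/\sqrt{n_0}$ lies in $K$, and $\xi=n_0\beta^2$. Let $q$ be an odd prime dividing $d$. It is unramified in $K$ and divides $n_0$ exactly once. The valuation of $\xi$ at each prime of $K$ above $q$ is therefore odd, and hence at least $1$. It follows that $\xi/d'$ is an algebraic integer, where $d'\ge d/2$ is the odd part of $d$. The norm of $\xi/d'$ is a nonzero rational integer, and $|\sigma(\xi)|\le\exp(2|\log\sigma(\eta)|)$. Thus
\begin{equation}\label{lower}
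\log d'\le\Av_\sigma\log|\sigma(\xi)|\le2\,\Av_\sigma|\log\sigma(\eta)|.
\end{equation}
Combining \eqref{upper} and \eqref{lower}, we find that $\rho\ge\frac M4(\log d-\log2-8)\geq2^{k-3}(\log d-9)$.
\end{proof}

\section{Proof of the main theorem}\label{Sec4}

It remains to show that a set of integers containing no monochromatic cube is small. We state this in a form that also serves the appendix. Let $\nu(n)$ be the number of distinct prime factors of $n$.

\begin{proposition}\label{Pcount}
Let $\Phi$ be a function from the squarefree integers $n>1$ to $(0,\infty]$, and let $C\ge2$. Suppose that for every $k\ge2$, the $k$-factorizations $(d;p_1,\ldots,p_k)$ with all $p_i>C$ and $\Phi(dp_1\cdots p_k)<\infty$ can be colored so that:
\begin{itemize}
\item[(a)] for each $d$ and each $T\ge1$, those with $\Phi(dp_1\cdots p_k)\le T$ receive at most $2T\cdot2^{Ck(\nu(d)+k)}$ colors;
\item[(b)] every monochromatic cube has a vertex with $\Phi(n_v)\ge C^{-1}2^k(\log d-C)$.
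\end{itemize}
Then for $0<\alpha<1$, the number of squarefree $1<n\le x$ with $\Phi(n)\le2(\log x)^{1+\alpha\log2}$ is
\[\ll_{\alpha,C}\frac{x(\log\log x)^7}{(\log x)^{I(\alpha)}}.\qquad(x\to\infty)\]
\end{proposition}

In Section \ref{ssec:reduce}, we deduce Theorem \ref{T1} from this proposition. In Section \ref{ssec:box}, we prove a combinatorial lemma. In Section \ref{ssec:anatomy}, we show that most integers have enough large prime factors for that lemma to apply, and in Section \ref{ssec:end} we put the two together.

\subsection{Reduction to Proposition \ref{Pcount}}\label{ssec:reduce}
Take $\Phi=R$ and $C=9$, with the coloring \eqref{color}. For given $d$, the factorizations with $R(n)\le T$ receive at most $(T+1)M^{\nu(d)+1+k}$ colors, so (a) holds. Condition (b) follows from Theorem \ref{T2}.

Now write a nonsquare $D\le x$ as $f^2n$ with $n>1$ squarefree, so that $R(D)=R(n)$. Only $O(x/\log x)$ values of $D$ have $f>\log x$. If $f\le\log x$ and $x$ is large, then
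\[(\log x)^{1+\alpha\log2}\le2\big(\log(x/f^2)\big)^{1+\alpha\log2}.\]
We apply the proposition with $x/f^2$ in place of $x$ and sum over $f\le\log x$. Since $\sum f^{-2}$ converges, this gives the bound in Theorem \ref{T1}. The last assertion of the theorem follows on taking $\alpha$ close to $1$.

\subsection{Sets without boxes}\label{ssec:box}
A \emph{box} in $X_1\times\cdots\times X_k$ is a product of two-element subsets of the $X_i$. The following version of Erd\H{o}s's theorem \cite{E} allows the factors to have very different sizes.

\begin{lemma}\label{Lbox}
For $1\le i\le k$, let $\mu_i$ be a probability measure on a finite set $X_i$ which gives each point mass at most $a_i\le1$. Let $\mu$ be the product measure. If $A\subseteq X_1\times\cdots\times X_k$ contains no box, then
\[\mu(A)\le\sum_{i=1}^ka_i^{1/2^i}.\]
\end{lemma}

\begin{proof}
If $k=1$, then $A$ has at most one point. Let $k>1$, let $\mu'=\mu_2\times\cdots\times\mu_k$, and let $A_u\subseteq X_2\times\cdots\times X_k$ be the slice of $A$ above $u\in X_1$. For $u\ne u'$, the set $A_u\cap A_{u'}$ contains no box. By the Cauchy--Schwarz inequality and induction,
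\[\mu(A)^2\le\sum_{u,u'\in X_1}\mu_1(u)\mu_1(u')\,\mu'(A_u\cap A_{u'})\le a_1+\sum_{i=2}^ka_i^{1/2^{i-1}}.\]
The lemma follows because the square root is subadditive.
\end{proof}

\subsection{Integers with many large prime factors}\label{ssec:anatomy}
From now on, $x$ is large in terms of $\alpha$ and $C$, and implied constants may depend on both. Set
\[\Lambda=\log\log x,\qquad k=\lfloor\alpha\Lambda+\log_2(8C)\rfloor+1,\qquad y_i=\exp(2^i\Lambda^4),\qquad w=x^{1/\Lambda^2},\]
where $\log_2$ is the logarithm to base $2$. Then $2\le k\le\Lambda$, and $C<y_1<\cdots<y_k<w$, since $2^k\le(\log x)^{\log2}$.

\begin{lemma}\label{Lanat}
All but $O(x\Lambda^7(\log x)^{-I(\alpha)})$ integers $n\le x$ have distinct prime factors $p_1,\ldots,p_k$ with $y_i<p_i\le w$ for each $i$.
\end{lemma}

\begin{proof}
Let $\nu_i(n)$ be the number of distinct prime factors of $n$ in $(y_i,w]$. If $\nu_i(n)\ge k-i+1$ for all $i\le k$, then the $k$ largest prime factors of $n$ not exceeding $w$, in increasing order, have the required property. So each exceptional $n$ has $\nu_i(n)\le k-i$ for some $i\le k$.

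We use the standard bound
\[\sum_{n\le x}f(n)\ll x\exp\Big(-\sum_{p\le x}\frac{1-f(p)}p\Big),\]
valid for all multiplicative $f$ with values in $[0,1]$; see \cite[Chapter 0]{HT}. Taking $f(n)=\alpha^{\nu_i(n)}$ and using Mertens' theorem, we get
\[\sum_{n\le x}\alpha^{\nu_i(n)}\ll x\left(\frac{\log y_i}{\log w}\right)^{1-\alpha}=x\left(\frac{2^i\Lambda^6}{\log x}\right)^{1-\alpha}.\]
The number of exceptions is therefore at most
\[\sum_{i=1}^k\alpha^{i-k}\sum_{n\le x}\alpha^{\nu_i(n)}\ll x\Lambda^6(\log x)^{\alpha-1}\alpha^{-k}\sum_{i=1}^k\big(\alpha2^{1-\alpha}\big)^i.\]
Since $\log\alpha\le\alpha-1$, we have $\alpha2^{1-\alpha}\le1$, and the last sum is at most $\Lambda$. Finally, $\alpha^{-k}\ll(\log x)^{-\alpha\log\alpha}$.
\end{proof}

\subsection{Completion of the proof}\label{ssec:end}
Let $T=2(\log x)^{1+\alpha\log2}$. The number of $n\le x$ with $\nu(n)>\Lambda^2$ is at most
\[2^{-\Lambda^2}\sum_{n\le x}2^{\nu(n)}\le2^{-\Lambda^2}x(1+\log x)\ll x/\log x.\]
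We discard these integers, those with $n\le\sqrt x$, and the exceptions in Lemma \ref{Lanat}. Let $\mathcal B$ be the set of remaining squarefree $n\le x$ with $\Phi(n)\le T$. It suffices to show that $\#\mathcal B\ll x/\log x$.

For each $n\in\mathcal B$, choose one $k$-factorization $(d;p_1,\ldots,p_k)$ with $y_i<p_i\le w$. Then $d>x^{1/2}w^{-k}\ge x^{1/2-1/\Lambda}$, and so $\log d-C\ge\frac14\log x$. By the choice of $k$,
\[C^{-1}2^k(\log d-C)>8\cdot2^{\alpha\Lambda}\cdot\tfrac14\log x=T.\]
Hence, by (b), the chosen factorizations contain no monochromatic cube.

Let $X_i$ be the set of primes in $(y_i,x]$, and put $H_i=\sum_{p\in X_i}1/p$. Since $y_i<w$, Mertens' theorem gives $1\le H_i\le2\Lambda$. Give $p\in X_i$ the mass $1/(pH_i)$, which is at most $1/y_i$. Fix $d$ and a color, and let $A$ be the set of tuples $(p_1,\ldots,p_k)$ for which $(d;p_1,\ldots,p_k)$ is a chosen factorization of that color. A box in $A$ would give a monochromatic cube. As $y_i^{-1/2^i}=e^{-\Lambda^4}$, Lemma \ref{Lbox} shows that
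\[\sum_{(p_1,\ldots,p_k)\in A}\frac1{p_1\cdots p_k}\le(2\Lambda)^k\,k\,e^{-\Lambda^4}.\]
By (a) and the bounds $k\le\Lambda$ and $\nu(d)\le\Lambda^2$, at most $\exp(O(\Lambda^3))$ colors occur for each $d$. Therefore
\[\#\mathcal B\le\sum_{n\in\mathcal B}\frac xn\le x\exp\big(-\Lambda^4+O(\Lambda^3)\big)\sum_{d\le x}\frac1d\ll\frac x{\log x}.\]
This proves Proposition \ref{Pcount}, and with it Theorem \ref{T1}.

\appendix

\section{Elliptic curves and imaginary quadratic fields}

In this appendix we verify the hypotheses of Proposition \ref{Pcount} in two further settings. We keep the notation of Section \ref{Sec3}.

\subsection{Points on quadratic twists}
Let $E$ be the elliptic curve $Y^2=X^3+aX+b$, where $a,b\in\Z$ and $\Delta=4a^3+27b^2\ne0$. Let $\hat h$ be the canonical height on $E(\Qbar)$. It is a Galois invariant quadratic form which vanishes only on torsion points, and
\begin{equation}\label{canon}
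\hat h(P)=\tfrac12h_{\mathrm W}(X(P))+O_E(1),
\end{equation}
where $h_{\mathrm W}$ is the absolute logarithmic Weil height \cite[VIII.9]{Sil}. The rational points of the twist $E_n:nY^2=X^3+aX+b$ correspond to the points $P\in E(\Qbar)$ with $\sigma P=\chi_n(\sigma)P$ for all $\sigma\in G_\Q$. Let $H(n)$ be the least value of $\hat h$ on such points of infinite order, with $H(n)=\infty$ if there are none.

\begin{theorem}\label{TA}
Let $0<\alpha<1$. The number of squarefree $1<n\le x$ with $H(n)\le(\log x)^{1+\alpha\log2}$ is $\ll_{E,\alpha}x(\log\log x)^7(\log x)^{-I(\alpha)}$. In particular, for every $\epsilon>0$, almost all squarefree $n$ satisfy $H(n)>(\log n)^{1+\log2-\epsilon}$.
\end{theorem}

\begin{proof}
We replace $\Q$ by $J=\Q(E[2])$, which has degree at most $6$ and is unramified outside $2\Delta$. Let $G_J=\Gal(\Qbar/J)$. For each prime $\fp\nmid2\Delta$ of $J$, lying above the rational prime $p$, choose $g_\fp\in G_J$ in an inertia subgroup above $\fp$ with $g_\fp(\sqrt p)=-\sqrt p$. If $J(\sqrt\gamma)/J$ is ramified at $\fp$, then $J(\sqrt{\gamma p})/J$ is not, and so $g_\fp$ negates $\sqrt\gamma$. Only finitely many quadratic extensions of $J$ are unramified outside $2\Delta$. Choose a finite set $\Sigma\subset G_J$ such that each of them is moved by an element of $\Sigma$. As in Lemma \ref{Lgen}, the group of any Galois extension of $J$ of $2$-power degree is then generated by $\Sigma$ together with the $g_\fp$ for the primes $\fp\nmid2\Delta$ that ramify in it.

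If $H(n)<\infty$, choose a point $P_n$ attaining $H(n)$ and a point $Q_n$ with $MQ_n=P_n$. Define $\psi_n:G_J\to E[M]$ by
\[\sigma Q_n=\chi_n(\sigma)Q_n+\psi_n(\sigma).\]
Then $\psi_n(\sigma\tau)=\chi_n(\tau)\psi_n(\sigma)+\sigma\psi_n(\tau)$. So \eqref{word} holds, with $\kappa$ replaced by the action of $G_J$ on $E[M]$. This action is trivial on $E[2]$, so its image is a $2$-group. Hence $J(\sqrt n,E[M],Q_n)$ is a Galois extension of $J$ of $2$-power degree. It is unramified outside $2\Delta n$ by \cite[VII.4.1 and VIII.1.5]{Sil}. In particular, $\psi_n(g_\fp)=0$ for $\fp\nmid2\Delta n$.

Take $C>2|\Delta|$, and fix an ordering of the primes of $J$ above each rational prime. The color of $(d;p_1,\ldots,p_k)$ consists of the following values of $\psi_n$:
\begin{itemize}
\item its values on $\Sigma$;
\item its values at the $g_\fp$ with $\fp\mid d$ and $\fp\nmid2\Delta$;
\item for each $i$, the list of its values at the $g_\fp$ with $\fp\mid p_i$, padded with zeros to length $6$.
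\end{itemize}
There are at most $M^{2(\#\Sigma+6\nu(d)+6k)}$ colors for each $d$, so (a) holds once $C$ is large.

Consider a monochromatic cube. For each of our generators $g$, the function $v\mapsto\psi_v(g)$ again depends on at most one coordinate. The proof of Proposition \ref{Prel}, using Lemma \ref{Lchar}(i) with $A=E[M]$, shows that $\sum_v\psi_v=0$ on $G_J$. The point $Q=\sum_vQ_{n_v}$ therefore satisfies
\begin{equation}\label{Qconj}
\sigma Q=\sum_v\chi_v(\sigma)Q_{n_v}.\qquad(\sigma\in G_J)
\end{equation}
The characters $\chi_v$ of $G_\Q$ are distinct and the height pairing is Galois invariant, so the points $P_{n_v}$ are pairwise orthogonal. Since $MQ=\sum_vP_{n_v}$, we obtain
\begin{equation}\label{Qupper}
0<\hat h(Q)=M^{-2}\sum_vH(n_v)\le2^{2-k}\max_vH(n_v).
\end{equation}

If $\sigma$ fixes the compositum $JK$, then \eqref{Qconj} reads $\sigma Q=\chi_0(\sigma)Q$. Thus $X(2Q)\in JK$. Let $q\mid d$ be a prime not dividing $2\Delta$, so that $q$ is unramified in $JK$ and $E$ has good reduction at $q$. The inertia group of any prime of $\Qbar$ above $q$ fixes $JK$ and contains an element $\sigma$ with $\chi_0(\sigma)=-1$. So $Q$ and $\sigma Q=-Q$ have the same reduction, and $2Q$ reduces to the origin. Hence $X(2Q)$ has negative valuation at every prime of $JK$ above $q$. As $q$ is unramified, these primes together contribute at least $\log q$ to its height. Summing over $q$ and using \eqref{canon}, we get
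\[4\hat h(Q)=\hat h(2Q)\ge\tfrac12\log d-O_E(1).\]
With \eqref{Qupper}, this gives $\max_vH(n_v)\ge2^{k-5}(\log d-O_E(1))$. So (b) holds for large $C$, and Proposition \ref{Pcount} applies with $\Phi=H$.
\end{proof}

\subsection{The exponent of the class group}
A prime ideal above a split prime $p$ has order $\gg\log n/\log p$ in the class group of $\Q(\sqrt{-n})$. This observation underlies the lower bounds for the exponent of the class group given by Boyd and Kisilevsky \cite{BK} and Weinberger \cite{W} under the generalized Riemann hypothesis, and by Pappalardi \cite{Pa} for almost all $n$. By itself it cannot give more than $O(\log n)$.

\begin{theorem}\label{TB}
Let $\epsilon>0$. For almost all squarefree $n$, the class group of $\Q(\sqrt{-n})$ has an element of order greater than $(\log n)^{1+\log2-\epsilon}$.
\end{theorem}

\begin{proof}
The integers $n$ for which no odd prime $p\le z$ splits in $\Q(\sqrt{-n})$ have density $\prod_{2<p\le z}\frac{p+1}{2p}$ (here we impose the condition $(\frac{-n}p)\neq1$), and this tends to $0$ as $z\to\infty$. So it suffices to fix an odd prime $p$ and to treat the squarefree $n$ for which it splits. Let $\ord$ be a valuation of $\Qbar$ with $\ord(p)=1$. It selects a prime ideal $\fp$ of $\Q(\sqrt{-n})$ above $p$. Let $\Phi(n)$ be the order of $\fp$ in the class group, and put $\Phi(n)=\infty$ if $p$ does not split.

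Write $\fp^{\Phi(n)}=(\gamma)$, and let $\theta_n$ be any $M$th root of $\gamma/\bar\gamma$. Then $|\theta_n|=1$, $\ord(\theta_n)=\Phi(n)/M$, and $\theta_n$ is a unit away from $p$. Define $\psi_n$ by \eqref{psidef} with $\chi_{-n}$ in place of $\chi_n$. The field $\Q(\sqrt{-n},\zeta,\theta_n)$ is Galois of $2$-power degree and is unramified at all primes not dividing $2pn$. Take $C>p$, and color a $k$-factorization of $n$ by $\Phi(n)$ and the values of $\psi_n$ at $c$, at the $g_q$ with $q\mid2pd$, and at $g_{p_1},\ldots,g_{p_k}$. Then (a) holds.

Consider a monochromatic cube, with common value $\Phi(n_v)=r$. Lemma \ref{Lchar} is unaffected when every $\chi_v$ is multiplied by $\chi_{-1}$. So the proof of Proposition \ref{Prel} applies, and $\eta=\prod_v\theta_v$ satisfies \eqref{conj} with the characters $\chi_{-1}\chi_v$. It follows that all conjugates of $\eta$ have modulus $1$, that $\ord(\eta)>0$, and that
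\[\Av_\sigma|\ord(\sigma(\eta))|=r/M.\]
As in the proof of Theorem \ref{T2}, the nonzero number $\xi=(\eta-\eta^{-1})^2$ equals $-n_0\beta^2$ with $\beta\in K$, and $\xi/d'$ is integral away from $p$. Note that $p\nmid d$, since $p$ splits. The norm of $\xi/d'$ from $K$ is thus a nonzero element of $\Z[1/p]$. Since $|\sigma(\xi)|\le4$ and $\ord(\sigma(\xi))\ge-2|\ord(\sigma(\eta))|$, we conclude that
\[4/d'\ge p^{-2r/M},\qquad\text{and so}\qquad r\ge\frac{2^{k-2}(\log d-3)}{\log p}.\]
This gives (b) for large $C$, and Proposition \ref{Pcount} completes the proof.
\end{proof}

\end{document}
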